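\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.1cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rmrk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On the well-posedness of the relativistic Vlasov--Maxwell system\\ for bounded particle densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The relativistic Vlasov--Maxwell system has global weak solutions of finite energy, whose uniqueness is a long-standing problem.
We study it in three dimensions for initial particle densities that are merely bounded, integrable, and of bounded momentum support, and for initial fields in $H^1$.
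Our starting point is the approach of H\"agg and Berggren to Galbrun's equation, in which a hyperbolic system for Eulerian perturbations is paired with a transport equation for a Lagrangian displacement.
We prove that all finite energy weak solutions with the same data coincide up to a time $T^*>0$, which is finite only if the momenta become unbounded at $T^*$.
The competing solutions are not assumed to have bounded momenta or any additional regularity.
The solution depends H\"older continuously on the data, and $T^*$ is lower semicontinuous.
We have $T^*=\infty$ for spherically symmetric data and, granted a recently announced theorem on smooth solutions, for generic compactly supported densities and generic fields.
We do not prove that $T^*=\infty$ for all data.
\end{abstract}

\section{Introduction}
A collisionless plasma that interacts with its own electromagnetic field is described by the relativistic Vlasov--Maxwell system. For one species of particles, and in normalized units, it reads
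\begin{subequations}\label{eq:VM}
\begin{align}
\partial_tf+\nabla_x\cdot(vf)+\nabla_p\cdot\big((E+v\times B)f\big)&=0,\label{eq:Vlasov}\\
\partial_tE-\nabla\times B=-j[f],\qquad \partial_tB+\nabla\times E&=0,\label{eq:Maxwell}\\
\nabla\cdot E=\rho[f],\qquad \nabla\cdot B&=0.
\end{align}
\end{subequations}
Here $f(t,x,p)\geq0$ is the density of particles with position $x\in\R^3$ and momentum $p\in\R^3$, $v=p/\jp{p}$ with $\jp{p}=(1+|p|^2)^{1/2}$ is their velocity, $\rho[f]=\int f\dd p$, and $j[f]=\int vf\dd p$.

DiPerna and Lions~\cite{DiLi89} constructed global weak solutions of the Vlasov--Maxwell system, and Rein~\cite{Re04} treated the relativistic form~\eqref{eq:VM} in detail. Both works leave uniqueness open.
For the Vlasov--Poisson system, there is an intermediate theory modeled on Yudovich's theorem, in which bounded densities of compact support are unique although they may be discontinuous.
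We establish such a theory for system~\eqref{eq:VM}.
Our main result, Theorem~\ref{th:main}, concerns $f_0\in L^1\cap L^\infty$ with bounded momentum support and $E_0,B_0\in H^1$. Thus $f_0$ may be the characteristic function of any bounded measurable set, and the fields may be unbounded.
For such data, there is only one finite energy weak solution, for a positive time and then for as long as its momenta stay bounded.

\subsection{Previous works on the well-posedness of the Vlasov--Maxwell system}
Glassey and Strauss~\cite{GlSt86} proved that compactly supported $C^1$ densities and $C^2$ fields generate a unique classical solution, which persists as long as the momenta are bounded. Other proofs are due to Klainerman and Staffilani~\cite{KlSt02} and to Bouchut, Golse, and Pallard~\cite{BoGoPa03}. Luk and Strain~\cite{LuSt16} treat densities in weighted Sobolev spaces without compact support. A recent preprint~\cite{Op26} announces global existence for smooth data with compactly supported density. In all these works, $f$ has at least one derivative.

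The work closest to ours is by Cheverry and Ibrahim~\cite{ChIb25}. They use the Radon transform to bound the lifespan of smooth solutions from below in terms of weak norms of the data, of the same type as ours. Bouchut, Golse, and Pallard~\cite{BoGoPa04} showed that the field gains regularity because particles are slower than light. Jabin and Masmoudi~\cite{JaMa15} used the same gap in speed to construct particle flows in prescribed rough fields. Our Lemmas~\ref{lem:wave} and~\ref{lem:split} are versions of these known mechanisms.

For the Vlasov--Poisson system, uniqueness without derivatives of $f$ was proved by Robert~\cite{Ro97}, Loeper~\cite{Lo06}, and Miot~\cite{Mi16}. The latter two compare particle paths, as Dobrushin~\cite{Do79} did for smooth forces. These arguments rely on the derivative gained from Poisson's equation. Golse~\cite{Go12} obtained a Dobrushin estimate for a mollified version of system~\eqref{eq:VM}. We know of no such estimate for the system itself, and of no uniqueness theorem in three dimensions that covers general bounded densities.

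\section{Derivation of the displacement equations}\label{sec:derivation}
In this section, we rewrite Maxwell's equations and explain the plan of the proof.
Put $G=E+iB$ and $A(v)G=\re G+v\times\im G$. Then $A(v)G$ is the Lorentz force, $|A(v)G|\leq\sqrt2|G|$, and
\begin{equation}\label{eq:G}
\partial_tG=-i\nabla\times G-j[f],\qquad \nabla\cdot G=\rho[f].
\end{equation}
For a frequency $k\neq0$ with direction $\omega=k/|k|$, define the orthogonal projections
\[
\Pi_0=\omega\otimes\omega,\qquad \Pi_\pm=\tfrac12\big(I-\omega\otimes\omega\mp i\,\omega\times{}\big).
\]
They sum to $I$, and they diagonalize equation~\eqref{eq:G}:
\begin{equation}\label{eq:diag}
(\partial_t-i\sigma|k|)\,\Pi_\sigma\hat G=-\Pi_\sigma\widehat{j[f]},\qquad\sigma\in\{0,+1,-1\}.
\end{equation}

The rest of this section is formal and serves only as motivation.
The Eulerian perturbation $\delta f$ of a solution is driven by $\nabla_pf$, which is not available when $f$ is only bounded.
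In their study of Galbrun's equation, H\"agg and Berggren~\cite{HaBe19} define a Lagrangian displacement $w$ by a Lie transport equation driven by the Eulerian velocity perturbation. They observe that the relation $\delta\rho+\nabla\cdot(\rho w)=0$ is then propagated, so that it can be enforced through the choice of the initial displacement.
We apply this scheme in phase space, where displacements go back to Low~\cite{Lo58}. The flow $u=(v,A(v)G)$ is divergence free, and its perturbation is $\delta u=(0,A(v)\delta G)$. Hence
\begin{equation}\label{eq:constraint}
(\partial_t+\mathcal{L}_u)w=\delta u\quad\Longrightarrow\quad(\partial_t+u\cdot\nabla)\big(\delta f+\nabla\cdot(fw)\big)=0 .
\end{equation}
If the last bracket vanishes initially, we may replace $\delta f$ by $w=(\xi,\eta)$, and no derivative of $f$ is needed. Along a particle path $(X,P)$ with velocity $V$,
\begin{equation}\label{eq:lin}
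\dot\xi=\nabla v(P)\eta,\qquad\dot\eta=A(V)(\xi\cdot\nabla)G+\dot\xi\times B+A(V)\delta G .
\end{equation}

Three obstacles remain. First, the current that drives $\delta G$ contains a derivative of $f\xi$, while Maxwell's equations gain none. Second, the coefficient $\nabla G$ in equation~\eqref{eq:lin} is only square integrable. Section~\ref{sec:stability} removes both obstacles by dividing by $\sigma|k|+v\cdot k$, which does not vanish for $\sigma=\pm1$ and $|v|<1$. Third, a weak solution might contain particles arbitrarily close to the speed of light. Section~\ref{sec:confinement} excludes them by an energy argument.

\section{Preliminaries}\label{sec:prelim}
By a \emph{weak solution} on $[0,T]$, we mean a distributional solution of system~\eqref{eq:VM} with $0\leq f\in L^\infty((0,T)\times\R^6)$ and $G\in L^\infty(0,T;L^2)$ that is continuous in time with values in distributions and satisfies
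\begin{equation}\label{eq:energy}
\mathcal{E}(t):=\iint\jp{p}f(t)\dd x\dd p+\frac12\int|G(t)|^2\dd x\leq\mathcal{E}(0)<\infty\quad\text{for all }t\in[0,T].
\end{equation}
The solution is \emph{confined} on $[0,T]$, with bound $R$, if $f(t,x,p)=0$ for $|p|>R$ and $t\in[0,T]$.
The data $(f_0,G_0)$ are \emph{admissible}, with bounds $M$ and $R_0\geq1$, if
\[
0\leq f_0\leq M,\quad\|f_0\|_{L^1}\leq M,\quad f_0=0\text{ for }|p|>R_0,\quad\|G_0\|_{H^1}\leq M,\quad\nabla\cdot G_0=\rho[f_0].
\]
Every bounded, integrable $f_0\geq0$ of bounded momentum support forms an admissible datum together with its Coulomb field.
We rely on two published theorems.

\begin{thm}[Rein~\cite{Re04}, after DiPerna and Lions~\cite{DiLi89}]\label{th:Rein}
Let $0\leq f_0\in L^\infty$, $\jp{p}f_0\in L^1$, $G_0\in L^2$, and $\nabla\cdot G_0=\rho[f_0]$. Then there is a weak solution on $[0,\infty)$ with these data, and it satisfies $f\leq\|f_0\|_{L^\infty}$.
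\end{thm}

\begin{thm}[Superposition principle~{\cite[Theorem 3.4]{AmCr14}}]\label{th:super}
Let $(\nu_t)_{0\leq t\leq T}$ be a narrowly continuous family of finite nonnegative measures on $\R^n$. Suppose that $\partial_t\nu+\nabla\cdot(u\nu)=0$, where $u$ is a Borel field with $\int_0^T\!\int|u|(1+|z|)^{-1}\dd\nu_t\dd t<\infty$. Then there is a finite measure on $C([0,T];\R^n)$, concentrated on absolutely continuous integral curves of $u$, whose marginal at each time $t$ is $\nu_t$.
\end{thm}

We apply Theorem~\ref{th:super} to weak solutions, as was done for the Vlasov--Poisson system in~\cite{AmCoFi17}. Let $f\leq M$ and $e=\int\jp{p}f\dd p$. Splitting the integrals at $|p|=(e/M)^{1/4}$ gives, with an absolute constant $c$,
\begin{equation}\label{eq:interp}
\rho[f]\leq cM^{1/4}e^{3/4},\qquad\int\jp{p}^{-1}f\dd p\leq c(Me)^{1/2}.
\end{equation}
Thus $\rho[f]\in L^\infty(0,T;L^{4/3})$, and $u=(v,A(v)G)$ satisfies the integrability condition of Theorem~\ref{th:super}. Testing equation~\eqref{eq:Vlasov} with dilated cutoffs shows that mass is conserved, so $f$ is narrowly continuous. We obtain a \emph{path measure} $\mu$ with marginals $f(t)$, concentrated on solutions of
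\begin{equation}\label{eq:paths}
\dot X=V:=P/\jp{P},\qquad\dot P=A(V)G(t,X).
\end{equation}
We do not assume that $\mu$ is unique. Since the marginals are absolutely continuous, almost every path spends zero time in any given null set of $(t,x)$. Moreover, for Borel functions $\psi\geq0$,
\begin{equation}\label{eq:density}
\int\psi(X(t))\,\mathbf{1}_{\{|P(t)|\leq R\}}\dd\mu\leq\frac{4\pi}{3}MR^3\int\psi\dd x .
\end{equation}
The \emph{density of a Borel set of paths} is the family of marginals of $\mu$ restricted to that set. It lies between $0$ and $f$ and solves equation~\eqref{eq:Vlasov} with the same field $G$. If the solution is confined with bound $R$, then $|P|\leq R$ on $[0,T]$ for almost every path.

\subsection{Notations}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\R^3)$, and $b(D)$ for the Fourier multiplier with symbol $b(k)$.
For $0<\eps\leq1$, let $J_\eps=\vartheta(\eps D)$, where $0\leq\vartheta\leq1$ is smooth and radial, equals $1$ for $|k|\leq1$, and vanishes for $|k|\geq2$. Then $\|\psi-J_\eps\psi\|\leq\eps\|\nabla\psi\|$.

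When a weak solution has admissible data, we enlarge $M$ so that also $f\leq M$. We let $R\geq R_0$ denote a momentum bound, and $\beta=R/\jp{R}<1$. Constants $C$ depend only on $M$, $R$, and $T$, and are nondecreasing in $T$. In particular, $\|G(t)\|\leq C$ by inequality~\eqref{eq:energy}. For $\sigma=\pm1$ and $|v|\leq\beta$, we put
\begin{equation}\label{eq:b}
b_\sigma(k,v)=\frac{k}{\sigma|k|+v\cdot k}.
\end{equation}

\section{Confinement of weak solutions}\label{sec:confinement}
In this section, we show that every weak solution with admissible data is confined for a short time. We first describe the field generated by slow particles.

\subsection{The structure of the field}
The following lemma is proved in Appendix~\ref{app:wave}.

\begin{lem}\label{lem:wave}
Let $\sigma=\pm1$, and let $\partial_tW=i\sigma|D|W+S$ on $[0,T]$. Assume that $W(0)\in H^1$ and $S\in L^\infty(0,T;H^1)$ are divergence free, with Fourier transforms supported in a fixed ball. Put $K=\|\nabla W(0)\|+\int_0^T\|\nabla S\|\dd t$.
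Then there is a Borel function $W^*(t,x)$ such that $|b(D)W|\leq W^*\sup|b|$ everywhere, for all continuous $b$ that are homogeneous of degree zero. For every Lipschitz curve $X:[0,T']\to\R^3$ with $T'\leq T$,
\begin{align}
\int_0^{T'}W^*(t,X)^2\dd t&\leq\frac{cK^2}{1-\beta}&&\text{if }|\dot X|\leq\beta,\label{eq:timelike}\\
\int_0^{T'}|\dot X\cdot W(t,X)|^2\dd t&\leq cK^2&&\text{if }|\dot X|\leq1,\label{eq:causal}
\end{align}
where $c$ is an absolute constant.
\end{lem}

Consider a weak solution on $[0,T]$ with admissible data. Let $\mathcal{A}$ be a Borel set of paths along which $|P|\leq R$ on $[0,T]$, and let $g$ be its density. Since $j[g]\in L^\infty(0,T;L^2)$, the problem
\begin{equation}\label{eq:Gamma}
\partial_t\Gamma=-i\nabla\times\Gamma-j[g],\qquad\Gamma(0)=G_0,
\end{equation}
has exactly one solution in $L^\infty(0,T;L^2)$, and it belongs to $C([0,T];L^2)$. The energy identity for problem~\eqref{eq:Gamma} and the relation $\frac{d}{dt}\jp{P}=V\cdot E$ give
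\begin{equation}\label{eq:balances}
\frac12\|\Gamma(t)\|^2-\frac12\|G_0\|^2=-\int_0^t\!\!\int\re\Gamma\cdot j[g],\qquad
\iint\jp{p}\big(g(t)-g(0)\big)=\int_0^t\!\!\int E\cdot j[g].
\end{equation}

\begin{lem}\label{lem:split}
We have $\|\Gamma(t)\|_{H^1}\leq C$ for all $t\in[0,T]$, and $\Gamma=N+W_++W_-$, where
\begin{equation}\label{eq:N}
|N|\leq C,\qquad|N(t,x)-N(t,y)|\leq C|x-y|\Big(1+\log_+\frac1{|x-y|}\Big),
\end{equation}
and where the fields $W_\sigma$ are divergence free and satisfy
\begin{equation}\label{eq:W}
\partial_tW_\sigma=i\sigma|D|W_\sigma+S_\sigma,\qquad\|W_\sigma(t)\|_{H^1}+\|S_\sigma(t)\|_{H^1}\leq C.
\end{equation}
If $\mathcal{A}$ has full measure, then $\Gamma=G$, the energy $\mathcal{E}$ is constant, and
\begin{equation}\label{eq:S}
\|b_\sigma(D,v)S_\sigma(t)\|_{L^\infty}\leq C\quad\text{for }|v|\leq\beta.
\end{equation}
\end{lem}
\begin{proof}
Since $\partial_t\rho[g]+\nabla\cdot j[g]=0$, we have $\nabla\cdot\Gamma(t)=\rho[f_0]-\rho[g(0)]+\rho[g(t)]$, which is bounded in $L^1\cap L^\infty$. Put $N_0=\Pi_0(D)\Gamma=\nabla\Delta^{-1}\nabla\cdot\Gamma$. For $\sigma=\pm1$, define
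\[
a_\sigma(k,p)=\frac{\Pi_\sigma v}{i(\sigma|k|+v\cdot k)},\qquad\hat N_\sigma(t,k)=\int_{\mathcal{A}}a_\sigma(k,P(t))\,e^{-ik\cdot X(t)}\dd\mu .
\]
Differentiating along the paths~\eqref{eq:paths}, we find that
\[
(\partial_t-i\sigma|k|)\hat N_\sigma=-\Pi_\sigma\widehat{j[g]}+\int_{\mathcal{A}}(\dot P\cdot\nabla_p)a_\sigma\,e^{-ik\cdot X}\dd\mu .
\]
By the analogue of equation~\eqref{eq:diag} for $\Gamma$, the divergence free field $W_\sigma=\Pi_\sigma(D)\Gamma-N_\sigma$ solves the equation in~\eqref{eq:W}. With $F=A(v)G$, we have
\[
N_\sigma=\int a_\sigma(D,p)g\dd p,\qquad S_\sigma=-\sum_{l=1}^3\int(\partial_{p_l}a_\sigma)(D,p)(F_l\,g)\dd p .
\]

The symbols $a_\sigma$, $\nabla_pa_\sigma$, and $b_\sigma\nabla_pa_\sigma$ are homogeneous of degree $-1$ and smooth for $k\neq0$, uniformly for $|p|\leq R$ and for velocities bounded by $\beta$. Both $g$ and $Fg$ are bounded in $L^1\cap L^2(\R^6)$, and $|k|^{-1}$ is locally square integrable. Hence $N_0$, $N_\sigma$, and $S_\sigma$ are bounded in $H^1$. By Duhamel's formula, so are $W_\sigma$ and $\Gamma$.

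The kernels of these symbols are homogeneous of degree $-2$ and smooth away from the origin. They are thus bounded by $C|x|^{-2}$, and their gradients by $C|x|^{-3}$. Since $\rho[g]$ and $\nabla\cdot\Gamma$ are bounded in $L^1\cap L^\infty$, the usual estimate of the Coulomb field gives bounds~\eqref{eq:N} for $N=N_0+N_++N_-$.

If $\mathcal{A}$ has full measure, then $g=f$ and $\Gamma=G$, and adding identities~\eqref{eq:balances} shows that $\mathcal{E}$ is constant. Finally,
\[
|b_\sigma(D,v)S_\sigma(t,x)|\leq C\int\frac{|G(t,y)|}{|x-y|^2}\dd y\leq C\big(\|G(t)\|_{L^6}+\|G(t)\|\big)\leq C.\qedhere
\]
\end{proof}

\begin{rmrk}
Suppose that a weak solution with admissible data is confined on $[0,t_1]$. By Lemma~\ref{lem:split}, its state at $t_1$ is admissible and $\mathcal{E}(t_1)=\mathcal{E}(0)$. It is therefore a weak solution with admissible data also when $t_1$ is taken as the initial time. We refer to this as \emph{restarting} at $t_1$.
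\end{rmrk}

\begin{lem}\label{lem:trace}
Let $\Gamma$ be as above. For almost every path of any weak solution on $[0,T]$,
\[
\int_0^T|\dot X\cdot\Gamma(t,X)|^2\dd t\leq C,\qquad\text{and}\qquad\int_0^{T'}|\Gamma(t,X)|^2\dd t\leq C\ \text{ whenever }|\dot X|\leq\beta\text{ on }[0,T'].
\]
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:wave} and~\ref{lem:split}, the bounds hold for $N+J_\eps(W_++W_-)$, uniformly in $\eps$. Along $\eps=2^{-n}$, these fields converge to $\Gamma$ outside a null set of $(t,x)$. Almost every path spends zero time in that set, so Fatou's lemma applies.
\end{proof}

\subsection{Fast particles are absent for a short time}
The idea is that fast particles radiate an energy proportional to their mass, and that this is too little to have accelerated them.

\begin{thm}\label{th:confine}
There is a time $\tau>0$, depending only on $M$ and $R_0$, with the following property. Every weak solution on $[0,T]$ with admissible data and $f\leq M$ is confined on $[0,\min(\tau,T)]$, with bound $R_0+1$.
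\end{thm}
\begin{proof}
Let $R=R_0+1$. We may assume that $T\leq\tau\leq1$, so that all constants depend only on $M$ and $R_0$. Let $\mathcal{A}$ be the set of paths with $|P|\leq R$ on $[0,T]$, let $\mathcal{B}$ be its complement, and put $\alpha=\mu(\mathcal{B})$. Write $f=g+h$, where $g$ and $h$ are the densities of $\mathcal{A}$ and $\mathcal{B}$. Let $\Gamma$ solve problem~\eqref{eq:Gamma}. Then $\Lambda=G-\Gamma$ solves Maxwell's evolution equation with current $j[h]$ and $\Lambda(0)=0$.

We apply $J_\eps$ to the equations for $\Gamma$ and $\Lambda$, differentiate $(J_\eps\Gamma,J_\eps\Lambda)$, and let $\eps\to0$. This gives
\begin{equation}\label{eq:cross}
\re(\Gamma(t),\Lambda(t))=-\int_0^t\!\!\int\re\Lambda\cdot j[g]-\int_0^t\!\!\int\re\Gamma\cdot j[h].
\end{equation}
The limit is justified because, uniformly in time, $\Lambda$ and $j[g]$ lie in $L^2$, $\Gamma$ lies in $H^1\subset L^4$, and $\rho[h]$ lies in $L^{4/3}$.
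We now insert $G=\Gamma+\Lambda$ and $f=g+h$ in inequality~\eqref{eq:energy} and use identities~\eqref{eq:balances} and~\eqref{eq:cross}. The three terms that contain $j[g]$ cancel, and we are left with
\[
\frac12\|\Lambda(t)\|^2+\iint\jp{p}h(t)\leq\iint\jp{p}h(0)+\int_{\mathcal{B}}\int_0^t\dot X\cdot\re\Gamma(s,X)\dd s\dd\mu .
\]
The first term on the right is at most $\jp{R_0}\alpha$. The second is at most $C\alpha$ by the first bound in Lemma~\ref{lem:trace}, which holds at any speed. Therefore
\begin{equation}\label{eq:Lambda}
\|\Lambda(t)\|^2\leq C\alpha\quad\text{for }t\in[0,T].
\end{equation}

For a path in $\mathcal{B}$, let $t_*$ be the first time at which $|P|=R$. For almost every such path, $|P(0)|\leq R-1$, and the second bound in Lemma~\ref{lem:trace} gives
\[
1\leq|P(t_*)-P(0)|\leq C\sqrt\tau+\sqrt2\int_0^{t_*}|\Lambda(t,X)|\dd t .
\]
If $C\sqrt\tau\leq1/2$, it follows that
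\[
\frac18\leq\tau\int_0^T|\Lambda(t,X)|^2\,\mathbf{1}_{\{|P|\leq R\}}\dd t .
\]
We integrate over $\mathcal{B}$ and use bounds~\eqref{eq:density} and~\eqref{eq:Lambda} to obtain $\alpha\leq C\tau^2\alpha$. Hence $\alpha=0$ if $\tau$ is small enough.
\end{proof}

\section{A stability estimate for confined solutions}\label{sec:stability}
In this section, $(f_1,G_1)$ and $(f_2,G_2)$ are weak solutions on $[0,T]$ with admissible data and equal mass, both confined with bound $R$. We put $\delta G=G_1-G_2$ and
\[
d(t)=\mathcal{W}_2\big(f_1(t),f_2(t)\big)+\|\delta G(t)\|,
\]
where $\mathcal{W}_2$ is the quadratic Wasserstein distance on $\R^6$. We assume that $d(0)\leq1$.

\subsection{Construction of the Lagrangian displacement}
Let $\pi$ be an optimal coupling of $f_1(0)$ and $f_2(0)$. Let $\mu_i^z$ be the probability measures obtained by disintegrating the path measure $\mu_i$ with respect to the initial point $z$. Then
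\[
m=\int\mu_1^{z_1}\otimes\mu_2^{z_2}\dd\pi(z_1,z_2)
\]
is a measure on pairs of paths, with marginals $\mu_1$ and $\mu_2$. We write $\|\cdot\|_m$ for the norm of $L^2(m)$, and define the displacement by
\[
\xi=X_1-X_2,\qquad\eta=P_1-P_2 .
\]
For every bounded Borel function $\psi$ and every $t$,
\begin{equation}\label{eq:exact}
\iint\psi\,(f_1-f_2)(t)=\int\big[\psi(X_1,P_1)-\psi(X_2,P_2)\big](t)\dd m .
\end{equation}
This is the exact form of the relation $\delta f+\nabla\cdot(fw)=0$ from~\eqref{eq:constraint}. The choice of $\pi$ corresponds to the choice of the initial displacement in~\cite{HaBe19}.
The map $p\mapsto v$ is $1$-Lipschitz. Together with Lemma~\ref{lem:trace}, this shows that for almost every pair,
\begin{equation}\label{eq:accel}
|\dot\xi|=|V_1-V_2|\leq|\eta|,\qquad\int_0^T\big(|\dot V_1|^2+|\dot V_2|^2+|G_1(t,X_2)|^2\big)\dd t\leq C .
\end{equation}

\subsection{The displacement controls the field}
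\begin{lem}\label{lem:field}
For $t\in[0,T]$,
\[
\|\delta G(t)\|\leq\|\delta G(0)\|+C\,\Big\|\sup_{s\leq t}|\xi(s)|+\Big(\int_0^t|\eta|^2\dd s\Big)^{1/2}\Big\|_m .
\]
\end{lem}
\begin{proof}
Let $\phi$ solve $\partial_s\phi=-i\nabla\times\phi$, with $\hat\phi(t)\in C_0^\infty(\R^3\setminus\{0\})$ and $\|\phi(t)\|=1$. Such $\phi(t)$ are dense in the unit sphere of $L^2$. Since $-i\nabla\times{}$ is skew-adjoint, identity~\eqref{eq:exact} gives $|(\delta G(t),\phi(t))|\leq\|\delta G(0)\|+|I|$, where
\[
I=\int\!\!\int_0^t\big[V_1\cdot\phi(s,X_1)-V_2\cdot\phi(s,X_2)\big]\dd s\dd m .
\]
For $|v|\leq\beta$, define the scalar function $\chi(s,x,v)$ by
\[
\hat\chi=\frac{k\cdot\hat\phi}{i|k|^2}+\sum_{\sigma=\pm1}\frac{v\cdot\Pi_\sigma\hat\phi}{i(\sigma|k|+v\cdot k)} .
\]
Because $\partial_s\Pi_\sigma\hat\phi=i\sigma|k|\Pi_\sigma\hat\phi$ for $\sigma\in\{0,\pm1\}$, we have $(\partial_s+v\cdot\nabla_x)\chi=v\cdot\phi$. We differentiate $\chi(s,X_1,V_1)$ and $\chi(s,X_2,V_1)$, with the \emph{same} velocity argument in both, and subtract:
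\begin{equation}\label{eq:dual}
\begin{aligned}
V_1\cdot\phi(s,X_1)-V_2\cdot\phi(s,X_2)={}&\frac{d}{ds}\big[\chi(s,X_1,V_1)-\chi(s,X_2,V_1)\big]\\
&-\dot V_1\cdot\big[\nabla_v\chi(s,X_1,V_1)-\nabla_v\chi(s,X_2,V_1)\big]\\
&+(V_1-V_2)\cdot\big[\phi(s,X_2)-\nabla_x\chi(s,X_2,V_1)\big].
\end{aligned}
\end{equation}
The difference of the accelerations does not appear in this identity.

Put $\Phi=|\phi|+\sup_{|v|\leq\beta}(|\nabla_x\chi|+|\nabla_x\nabla_v\chi|)$. All derivatives of $\hat\chi$ in $v$, up to order three, are bounded by $C|\hat\phi|/|k|$. Sobolev's embedding in $v$ and Plancherel's theorem thus give $\|\Phi(s)\|\leq C$.
Let $\mathcal{M}$ be the Hardy--Littlewood maximal operator in $x$. For $\psi\in C^1(\R^3)$ and all $x,y$,
\[
|\psi(x)-\psi(y)|\leq c|x-y|\big(\mathcal{M}|\nabla\psi|(x)+\mathcal{M}|\nabla\psi|(y)\big);
\]
see~\cite{Ha96}, and see~\cite{CrDe08} for its use in comparing flows.
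Put $\Psi(s)=\mathcal{M}\Phi(s,X_1)+\mathcal{M}\Phi(s,X_2)$. By bound~\eqref{eq:density} and the maximal theorem, $\|\Psi(s)\|_m\leq C$ for every $s$. Identity~\eqref{eq:dual} yields
\[
|I|\leq C\int\Big(|\xi(0)|\Psi(0)+|\xi(t)|\Psi(t)+\int_0^t\big(|\dot V_1||\xi|+|\eta|\big)\Psi\dd s\Big)\dd m .
\]
We conclude by the Cauchy--Schwarz inequality, first in $s$, where we use bound~\eqref{eq:accel}, and then in $m$.
\end{proof}

\subsection{The field controls the displacement}
Write $G_1=N+W$, with $W=W_++W_-$ as in Lemma~\ref{lem:split}. Although $W$ need not be bounded, its difference quotient between two paths is essentially the time derivative of a square integrable function.

\begin{lem}\label{lem:secant}
Let $0<\eps\leq1$. For almost every pair of paths, there are matrix valued functions $Q$ and $\tilde Q$ on $[0,T]$, with $Q$ absolutely continuous, such that
\[
J_\eps W(t,X_1)-J_\eps W(t,X_2)=(\dot Q+\tilde Q)\xi,\qquad\int_0^T\big(|Q|^2+|\tilde Q|\big)\dd t\leq C,\qquad|Q|\leq C\eps^{-1/2}.
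\]
\end{lem}
\begin{proof}
For $\theta\in[0,1]$, let $X^\theta=X_2+\theta\xi$ and $V^\theta=\dot X^\theta$. Then $|V^\theta|\leq\beta$, and $\|\dot V^\theta\|_{L^2(0,T)}\leq C$ by bound~\eqref{eq:accel}. We let $b_\sigma(D,v)$ act on vector fields by the tensor product, as $\nabla$ does. Definition~\eqref{eq:b} gives $i(\sigma|k|+v\cdot k)b_\sigma=ik$. Differentiating under the Fourier integral and using equation~\eqref{eq:W}, we obtain
\[
\frac{d}{dt}\big[b_\sigma(D,V^\theta)J_\eps W_\sigma\big]=\nabla J_\eps W_\sigma+(\dot V^\theta\cdot\nabla_v)b_\sigma(D,V^\theta)J_\eps W_\sigma+b_\sigma(D,V^\theta)J_\eps S_\sigma,
\]
where all fields are evaluated at $(t,X^\theta(t))$. The claimed identity therefore holds with
\begin{align*}
Q&=\sum_{\sigma=\pm1}\int_0^1b_\sigma(D,V^\theta)J_\eps W_\sigma\dd\theta,\\
\tilde Q&=-\sum_{\sigma=\pm1}\int_0^1\big[(\dot V^\theta\cdot\nabla_v)b_\sigma(D,V^\theta)J_\eps W_\sigma+b_\sigma(D,V^\theta)J_\eps S_\sigma\big]\dd\theta .
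\end{align*}
The symbols $b_\sigma$ and $\nabla_vb_\sigma$ are bounded by $C$. Hence the terms with $W_\sigma$ are at most $C(J_\eps W_\sigma)^*$ and $C|\dot V^\theta|(J_\eps W_\sigma)^*$, and bound~\eqref{eq:timelike} applies to each curve $X^\theta$. The term with $S_\sigma$ is bounded by estimate~\eqref{eq:S}, since $J_\eps$ is uniformly bounded on $L^\infty$. Finally,
\[
|Q|\leq C\sum_{\sigma=\pm1}\int_{|k|\leq2/\eps}|\hat W_\sigma|\dd k\leq C\eps^{-1/2}\sum_{\sigma=\pm1}\|\nabla W_\sigma\|.\qedhere
\]
\end{proof}

\begin{thm}\label{th:stability}
Under the assumptions of this section, $d(t)\leq C\,d(0)^{1/4}$ for all $t\in[0,T]$.
\end{thm}
\begin{proof}
Fix $0<\eps\leq1$ and put $L=1+\log(1/\eps)\leq1/\eps$. Estimate~\eqref{eq:N} implies that $|N(t,x)-N(t,y)|\leq CL(|x-y|+\eps)$. Suppressing the time argument, we write
\[
\dot\eta=A(V_1)\big[G_1(X_1)-G_1(X_2)\big]+\big[A(V_1)-A(V_2)\big]G_1(X_2)+A(V_2)\delta G(X_2).
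\]
In the first term, we split $G_1=N+J_\eps W+(W-J_\eps W)$ and use Lemma~\ref{lem:secant}. We remove the resulting term $A(V_1)\dot Q\xi$ by introducing
\[
\zeta=\eta-A(V_1)Q\xi ,
\]
in analogy with the quasi-derivative for Sturm--Liouville equations with distributional potentials~\cite{SaSh99}. This gives
\[
|\dot\zeta|\leq C\big(L+|\dot V_1||Q|+|\tilde Q|\big)|\xi|+C\big(|Q|+|G_1(X_2)|\big)|\eta|+C\gamma,
\]
where
\[
\gamma=L\eps+|\delta G(X_2)|+|W-J_\eps W|(X_1)+|W-J_\eps W|(X_2).
\]
By bounds~\eqref{eq:density} and~\eqref{eq:W},
\begin{equation}\label{eq:gamma}
\|\gamma(t)\|_m\leq C\big(L\eps+\|\delta G(t)\|\big).
\end{equation}

As in~\cite{Mi16}, we take advantage of the second order structure, and put $y=\sqrt L\,|\xi|+|\zeta|$. Since $|\dot\xi|\leq|\eta|\leq|\zeta|+\sqrt2|Q||\xi|$, we find that
\[
\dot y\leq(\nu+q)y+C\gamma,\qquad\nu=C\sqrt L,\qquad q=C\big(1+|Q|^2+|\tilde Q|+|\dot V_1|^2+|G_1(X_2)|^2\big).
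\]
By Lemma~\ref{lem:secant} and bound~\eqref{eq:accel}, $\int_0^Tq\dd t\leq C$ for almost every pair, uniformly in $\eps$. Gr\"onwall's lemma, applied to each pair, shows that $Y(t)=\sup_{s\leq t}y(s)$ satisfies
\begin{equation}\label{eq:Y}
e^{-\nu t}Y(t)\leq C\Big(y(0)+\int_0^te^{-\nu s}\gamma(s)\dd s\Big).
\end{equation}
Lemma~\ref{lem:secant} also gives
\[
\|y(0)\|_m\leq C\eps^{-1/2}d(0),\qquad\Big(\int_0^t|\eta|^2\dd s\Big)^{1/2}\leq CY(t),\qquad|\eta(t)|\leq C\eps^{-1/2}Y(t).
\]
In particular, $\|\delta G(t)\|\leq d(0)+C\|Y(t)\|_m$ by Lemma~\ref{lem:field}. The norm $\|Y(T)\|_m$ is finite, because $|\eta|\leq2R$ and $|\xi|\leq|\xi(0)|+2T$. We take the norm of inequality~\eqref{eq:Y}, insert estimate~\eqref{eq:gamma}, and apply Gr\"onwall's lemma to $e^{-\nu t}\|Y(t)\|_m$. The result is
\[
\|Y(t)\|_m\leq Ce^{\nu T}\big(\eps^{-1/2}d(0)+L\eps\big).
\]
Since $m$ couples $f_1(t)$ and $f_2(t)$, we arrive at
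\[
d(t)\leq Ce^{C\sqrt L}\big(\eps^{-1}d(0)+L\eps^{1/2}\big).
\]
Note that $Le^{C\sqrt L}\leq C\eps^{-1/8}$. If $d(0)=0$, we let $\eps\to0$. Otherwise, we choose $\eps=d(0)^{2/3}$.
\end{proof}

\section{Well-posedness}\label{sec:main}
We now combine Theorems~\ref{th:confine} and~\ref{th:stability}.

\begin{thm}\label{th:main}
For admissible data $(f_0,G_0)$, there is a time $T^*\in(0,\infty]$, bounded below in terms of $M$ and $R_0$ only, and a global weak solution $(f,G)$ with the following properties.
\begin{enumerate}
\item[(i)] Every weak solution with these data coincides with $(f,G)$ at all times $t<T^*$ at which it is defined.
\item[(ii)] For $T<T^*$, the solution $(f,G)$ is confined on $[0,T]$, conserves energy there, and satisfies $G\in C([0,T];L^2)\cap L^\infty(0,T;H^1)$.
\item[(iii)] If some weak solution with these data is confined on $[0,T]$, then $T<T^*$. If $T^*<\infty$, then the momentum support of $f$ is unbounded on $[0,T^*)$.
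\end{enumerate}
\end{thm}
\begin{proof}
We first claim that if one weak solution with these data is confined on $[0,T]$, then every other one coincides with it on their common interval of definition in $[0,T]$. By continuity in time, there is a largest $t_1$ such that the two agree on $[0,t_1]$. Suppose that $t_1$ is not the end of the common interval. Both solutions are confined on $[0,t_1]$, so both can be restarted at $t_1$. By Theorem~\ref{th:confine}, both are confined slightly beyond $t_1$, and by Theorem~\ref{th:stability}, they agree there. This contradiction proves the claim.

Let $(f,G)$ be the solution from Theorem~\ref{th:Rein}, and let $T^*$ be the supremum of all $T$ such that it is confined on $[0,T]$. Theorem~\ref{th:confine} gives $T^*\geq\tau$. Property~(i) follows from the claim, and property~(ii) from Lemma~\ref{lem:split}.
If some solution is confined on $[0,T]$, then so is $(f,G)$, by the claim. Restarting at $T$ and using Theorem~\ref{th:confine}, we get $T<T^*$. Finally, if $T^*<\infty$ and the momenta were bounded on $[0,T^*)$, then continuity in time would make $(f,G)$ confined on $[0,T^*]$, which we have just excluded.
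\end{proof}

The next theorem shows that Theorem~\ref{th:stability} applies to all data near a given datum.

\begin{thm}\label{th:lsc}
Fix $M$ and $R_0$, an admissible datum with these bounds, and a time $T$ less than its lifespan $T^*$. There is a $\delta>0$ such that every admissible datum with the same bounds and mass, and at distance $d(0)\leq\delta$, has lifespan greater than $T$.
\end{thm}
\begin{proof}
Let $(f_1,G_1)$ and $(f_2,G_2)$ be the solutions from Theorem~\ref{th:main} for the given and the nearby datum. By Lemmas~\ref{lem:wave} and~\ref{lem:split}, there is a constant $C_1$ such that $\int_0^{T'}|\dot X\cdot J_\eps G_1(t,X)|\dd t\leq C_1$ for all $\eps$, all $T'\leq T$, and all curves with $|\dot X|\leq1$. Let $R_1\geq\jp{R_0}+C_1+1$ be a momentum bound for $f_1$ on $[0,T]$, and put $R=R_1+1$.

Let $T'\leq T$ be the largest time such that $f_2$ is confined on $[0,T']$ with bound $R$. Along almost every path of the second solution, and for $t\leq T'$,
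\[
\jp{P(t)}-\jp{P(0)}=\re\int_0^tV\cdot\big[J_\eps G_1-J_\eps\delta G+(1-J_\eps)G_2\big](s,X)\dd s .
\]
The first term contributes at most $C_1$. By Bernstein's inequality and Theorem~\ref{th:stability}, the second contributes at most $C\eps^{-3/2}\delta^{1/4}$, provided that $\delta\leq1$.
For the third, decompose $G_2$ as in Lemma~\ref{lem:split}. Estimate~\eqref{eq:N} gives $|(1-J_\eps)N|\leq C\eps^{1/2}$. With $c_\sigma(k,v)=(1-\vartheta(\eps k))\,v/(i(\sigma|k|+v\cdot k))$, we have along the path
\[
V\cdot(1-J_\eps)W_\sigma=\frac{d}{ds}\big[c_\sigma(D,V)\cdot W_\sigma\big]-(\dot V\cdot\nabla_v)c_\sigma(D,V)\cdot W_\sigma-c_\sigma(D,V)\cdot S_\sigma .
\]
The symbols $c_\sigma$ and $\nabla_vc_\sigma$ vanish for $|k|\leq1/\eps$ and are bounded by $C/|k|$. They therefore map $H^1$ to $L^\infty$ with norm at most $C\eps^{1/2}$, and $|\int_0^tV\cdot(1-J_\eps)W_\sigma\dd s|\leq C\eps^{1/2}$ by bound~\eqref{eq:accel}. To justify this computation, we perform it for $J_{2^{-n}}W_\sigma$, which by bound~\eqref{eq:density} converges in $L^2(0,T')$ along almost every path.

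Choosing first $\eps$ and then $\delta$, we obtain $\jp{P}\leq\jp{R_0}+C_1+1\leq R_1$ on $[0,T']$. If $T'<T$, then restarting at $T'$ and using Theorem~\ref{th:confine} shows that the bound $R$ persists beyond $T'$, which is impossible. Hence $T'=T$, and Theorem~\ref{th:main}(iii) applies.
\end{proof}

We end with two cases of global uniqueness. The first adapts the classical momentum bound for symmetric plasmas~\cite{GlSc85,Ho90}.
For the second, let $\Omega$ be the ball of radius $R_0$ about the origin of $\R^6$, and fix $0<M_0<M|\Omega|$. Let $\mathcal{X}$ be the set of pairs $(f_0,G_0)$ such that $0\leq f_0\leq M\mathbf{1}_\Omega$, $\iint f_0=M_0$, $G_0\in H^1$, and $\nabla\cdot G_0=\rho[f_0]$. It is a closed subset of $L^2(\R^6)\times H^1$, and thus a complete metric space.

\begin{thm}\label{th:global}
\begin{enumerate}
\item[(i)] Let the data be admissible, with $f_0(Ox,Op)=f_0(x,p)$ and $G_0(Ox)=OG_0(x)$ for all rotations $O$. Then $T^*=\infty$.
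\item[(ii)] Assume that all admissible data with $f_0\in C_0^\infty$ and $G_0\in\bigcap_sH^s$ generate global $C^1$ solutions, as announced in~\cite{Op26}. Then $T^*=\infty$ for these data, and for all data in a dense $G_\delta$ subset of $\mathcal{X}$.
\end{enumerate}
In each case, there is exactly one global weak solution.
\end{thm}
\begin{proof}
(i) By uniqueness, the solution is rotationally invariant on $[0,T^*)$. Hence $G$ is radial, $B=0$, and $E=(4\pi)^{-1}x|x|^{-3}\int_{|y|<|x|}\rho[f]\dd y$. For $T<T^*$, let $R$ be the least momentum bound on $[0,T]$ that is at least $1$. By estimate~\eqref{eq:interp}, $|E|\leq C_0\min(R^3|x|,|x|^{-5/4})$, where $C_0$ depends only on the data.
Along a path, $\frac{d}{dt}(X\cdot P)=V\cdot P+X\cdot E\geq0$, so $|X|$ is first nonincreasing and then nondecreasing. Since $\frac{d}{dt}\jp{P}=|E|\frac{d}{dt}|X|$, we obtain
\[
R\leq\jp{R_0}+C_0\int_0^\infty\min(R^3r,r^{-5/4})\dd r\leq\jp{R_0}+5C_0R^{1/3}.
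\]
This bounds $R$ independently of $T$, and Theorem~\ref{th:main}(iii) applies.

(ii) On a finite time interval, the particles of such a $C^1$ solution stay in a compact set of positions, on which the field is bounded. Hence $f$ has compact support. By finite speed of propagation, $G$ is the $L^2$ solution of equation~\eqref{eq:G}, and energy is conserved. The solution is thus a confined weak solution, and $T^*=\infty$.

Smooth data are dense in $\mathcal{X}$. Indeed, we may mix $f_0$ with a small proportion of the uniform density of mass $M_0$ on $\Omega$, so that its supremum is less than $M$. We then cut it off near $\partial\Omega$, mollify it, and rescale it slightly to restore the mass. As field, we take the new Coulomb field plus a mollification of the divergence free part of $G_0$.
Convergence in $\mathcal{X}$ implies that $d(0)\to0$, so the sets $\{T^*>n\}$ are open by Theorem~\ref{th:lsc}. They contain the smooth data, and Baire's theorem completes the proof.
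\end{proof}

\section{Discussion}
The displacement allows us to compare two solutions without differentiating the particle density. As for Galbrun's equation, the divergence constraints cause no additional difficulty once they hold initially. The new ingredients here are identity~\eqref{eq:dual}, which controls the radiated field without any bound on the difference of accelerations, and Lemma~\ref{lem:secant}, which replaces a Lipschitz bound on that field. The splitting of paths in Theorem~\ref{th:confine} then extends uniqueness from confined solutions to all weak solutions that obey the energy inequality.

Our results do not settle uniqueness for all the data allowed in Theorem~\ref{th:Rein}. We use $G_0\in H^1$ in Lemma~\ref{lem:wave}, and we do not know whether this assumption can be weakened. Our constants depend on the momentum bound, so densities with unbounded momentum support are not covered. Finally, we have not excluded $T^*<\infty$ for exceptional rough data, and we make no claim about the solutions after such a time. Only Theorem~\ref{th:global}(ii) depends on the preprint~\cite{Op26}.

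\appendix
\section{Half waves along curves}\label{app:wave}
We prove Lemma~\ref{lem:wave}. For $r\in\R$ and $\omega\in\mathbb{S}^2$, define
\begin{align*}
U_0(r,\omega)&=(2\pi)^{-3}\int_0^\infty e^{i\lambda r}\,\hat W(0,\lambda\omega)\lambda^2\dd\lambda,\\
U_1(s,r,\omega)&=(2\pi)^{-3}\int_0^\infty e^{i\lambda(r-\sigma s)}\,\hat S(s,\lambda\omega)\lambda^2\dd\lambda,
\end{align*}
and put $U(t)=U_0+\int_0^tU_1(s)\dd s$ and $U^*=|U_0|+\int_0^T|U_1(s)|\dd s$. For almost every $\omega$, these integrals converge absolutely for all $r$. We have $|U(t)|\leq U^*$, and $\omega\cdot U=0$ since $W(0)$ and $S$ are divergence free. Plancherel's theorem in $r$ and Minkowski's inequality give
\[
\|U^*\|_{L^2(\R\times\mathbb{S}^2)}\leq cK .
\]
By Duhamel's formula and Fourier inversion in polar coordinates,
\[
b(D)W(t,x)=\int_{\mathbb{S}^2}b(\omega)\,U(t,\sigma t+x\cdot\omega,\omega)\dd\omega .
\]
We may thus take $W^*(t,x)=\int_{\mathbb{S}^2}U^*(\sigma t+x\cdot\omega,\omega)\dd\omega$.

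Let $|\dot X|\leq1$. For each $\omega$, the function $r(t)=\sigma t+X(t)\cdot\omega$ is Lipschitz and monotone, with $|\dot r|=\kappa:=1+\sigma\dot X\cdot\omega$. A change of variables gives
\begin{equation}\label{eq:change}
\int_{\mathbb{S}^2}\int_0^{T'}\kappa\,U^*(r(t),\omega)^2\dd t\dd\omega\leq\|U^*\|^2_{L^2(\R\times\mathbb{S}^2)}.
\end{equation}
If $|\dot X|\leq\beta$, then $\kappa\geq1-\beta$, and bound~\eqref{eq:timelike} follows by the Cauchy--Schwarz inequality in $\omega$.
For any speed up to $1$, we have $|\dot X+\sigma\omega|^2\leq2\kappa$, and hence
\[
|\dot X\cdot U|=|(\dot X+\sigma\omega)\cdot U|\leq\sqrt{2\kappa}\,U^*.
\]
Together with inequality~\eqref{eq:change}, this proves bound~\eqref{eq:causal}.\qed

\end{document}
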